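\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\Hom}{Hom}

\title{Convergence groups on the 2--sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dunwoody showed that a finitely generated convergence group on $S^2$ is accessible. Here we study the finitely presented ones, with no assumption of geometrical finiteness. Every such group is shown to be hyperbolic relative to its maximal virtually $\Z^2$ subgroups. Together with the recent proof of Cannon's conjecture, this implies that every torsion-free finitely presented convergence group on $S^2$ is isomorphic to a Kleinian group, as predicted by Martin and Skora. Finite generation suffices when the rational group ring embeds in a division ring.
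\end{abstract}

\section{Introduction}

A group of homeomorphisms of a sphere is a (discrete) \emph{convergence group} if it acts properly discontinuously on the space of triples of distinct points. Gehring and Martin \cite{GM} introduced these groups to capture the topological dynamics of Kleinian groups. On the circle they are all conjugate to Fuchsian groups, by work of Tukia, Gabai \cite{Ga} and Casson--Jungreis \cite{CJ}. Martin and Skora \cite{MS} conjectured that a convergence group on $S^2$ is covered by a Kleinian group, and in particular is isomorphic to one. Their decomposition theorems require accessibility, which Dunwoody \cite{Du} established for all finitely generated convergence groups on $S^2$ by means of folding sequences. Such a group therefore splits over finite subgroups into pieces with at most one end. This paper is about the pieces. Our convergence groups will always preserve orientation, which costs at most a passage to a subgroup of index two.

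Earlier work on the problem assumes that the action is cocompact on triples, or at least geometrically finite. The group is then hyperbolic \cite{Bo1} or relatively hyperbolic \cite{Ya}, and one is led to Cannon's conjecture and its relative forms; see \cite{HW}. A proof of Cannon's conjecture has recently appeared \cite{O}. Groves, Manning and Sisto \cite{GMS} had already deduced from it the relative version for torsion-free groups with boundary $S^2$. However, a convergence action need not be geometrically finite, even when it is Kleinian. For a general non-elementary action, Sun \cite{Su} showed that the group is acylindrically hyperbolic. On an arbitrary compact space little more can be expected, since any infinite finitely generated group can occur as a parabolic subgroup.

We show that on $S^2$ no assumption on the action is needed. \emph{Every finitely presented convergence group on $S^2$ is hyperbolic relative to its maximal virtually $\Z^2$ subgroups} (Theorem~\ref{hyp}). It is enough that the group be of type $FP_2$ over $\Q$. For Kleinian groups this statement is usually obtained from the compact core and Thurston's hyperbolization theorem. Here there is no 3--manifold and no metric to begin with. Using \cite{O} and \cite{GMS}, we deduce that \emph{every torsion-free finitely presented convergence group on $S^2$ is isomorphic to a Kleinian group} (Theorem~\ref{klein}).

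We also prove a form of Scott's theorem \cite{Sc}. \emph{A finitely generated convergence group on $S^2$ whose rational group ring embeds in a division ring is finitely presented}, and so is isomorphic to a Kleinian group (Theorem~\ref{core} and Corollary~\ref{final}). The hypothesis holds for torsion-free groups satisfying the Atiyah conjecture \cite{Li}. The preprint \cite{O} is used only to pass from relatively hyperbolic groups to Kleinian groups.

The proof takes place in the space of triples $T$, a 6--manifold whose compactly supported cohomology agrees with that of $\mathbb R^3$ in degrees at most 3. A loop in the Cayley graph is dual to a 2--cocycle on $T$, and a filling of the loop is dual to a 1--cochain. Each group element gives a point of view on the sphere. The 1--cochain can be made to vanish near all the points of view from which the loop looks small, and the convergence property leaves only subquadratically many others. What remains lies on the frontier of a cocompact part of $T$. It is controlled by the fact that each component of this frontier has a non-amenable or an elementary stabilizer.

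Several ideas are borrowed. The passage between chains and cochains, and the production of a Poincar\'e duality pair, are modelled on the coarse Alexander duality of Kapovich and Kleiner \cite{KK2}, although their bounded geometry hypothesis is not available here. The closing up of that pair is a variant of their doubling argument \cite{KK1}. For homological isoperimetric inequalities as a test of hyperbolicity see \cite{KiK,MP}. The use of a division ring to obtain finiteness follows Jaikin-Zapirain and Linton \cite{JL}.

Three things are not proved. We do not show that every finitely generated convergence group on $S^2$ is finitely presented. We do not show that the finitely presented ones are virtually torsion-free. Finally, our conclusions concern the isomorphism type of the group, and we make no claim that the given action is covered by a Kleinian action.

\section{Triples}

Throughout, $G$ is a convergence group of orientation-preserving homeomorphisms of $S^2$. Every sequence of distinct elements has a \emph{collapsing} subsequence $(g_n)$. This means that there are points $a,b$ with $g_n\to a$ locally uniformly on $S^2-\{b\}$. We call $b$ the \emph{repelling point}.

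We recall some facts from \cite{GM,Tu}. A subgroup that fixes a point, or contains no non-abelian free group, is finite, is virtually cyclic, or has a single limit point $p$. In the last case it acts properly discontinuously on the plane $S^2-\{p\}$, and so is conjugate to a discrete group of Euclidean or hyperbolic isometries. A \emph{cusp} is a point $p$ fixed by a subgroup isomorphic to $\Z^2$. Its stabilizer $G_p$ is conjugate to a Euclidean crystallographic group. The cusp stabilizers are the maximal virtually $\Z^2$ subgroups of $G$. A finitely generated amenable subgroup is finite, is virtually cyclic, or has finite index in a cusp stabilizer.

Let $T$ be the space of ordered triples of distinct points of $S^2$, and fix $t_0\in T$. Identifying $T$ with $PSL_2(\mathbb C)$ gives a trivial $SO(3)$--bundle $\pi\colon T\to\HH$. The action of $G$ on $T$ is proper. It is also free, because a non-trivial periodic element fixes just two points of $S^2$. Every element of $G$ is isotopic to the identity. Hence $G\backslash T$ is an orientable 6--manifold, and $G$ acts trivially on the homology and compactly supported cohomology of $T$. A subset of $T$ is \emph{cocompact} if it is closed, is invariant, and has compact image in $G\backslash T$.

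Compactify $T$ to $\overline T=T\cup S^2$ by declaring that $t_n\to\xi$ when $\pi(t_n)\to\xi$. Equivalently, each neighbourhood of $\xi$ eventually contains at least two coordinates of $t_n$. Thus homeomorphisms of $S^2$ extend to $\overline T$. Fix a metric $d$ on this compact space. A \emph{half-space} in $\overline T$ is the preimage of a closed half-space of $\HH$, together with its disc at infinity.

Suppose that a closed subset of $\overline T$ misses a point $b\in S^2$. Then $b$ has a neighbourhood in $S^2$ containing at most one coordinate of each triple in the subset. It follows that a collapsing sequence converges locally uniformly on $\overline T-\{b\}$. In particular:
\begin{equation}\label{three}
\parbox{0.85\textwidth}{For each $\varepsilon>0$ there is a number $c(\varepsilon)$ such that, given three points of $\overline T$, at most $c(\varepsilon)$ elements of $G$ send them to points pairwise at least $\varepsilon$ apart.}
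\end{equation}
Call $F\subset\overline T$ \emph{slight} if $\diam g(F\cup\{t_0\})\to0$ as $g$ leaves the finite subsets of $G$. Compact subsets of $T$ are slight, and a finite union of slight sets is slight.

Let $p$ be a cusp. Choose coordinates on $S^2$ in which $p=\infty$ and $G_p$ acts by Euclidean isometries. In these coordinates, the \emph{horoball} $O_m(p)\subset T$ is the preimage of the set of points of height greater than $m$ in upper half-space. Make these choices equivariantly. The \emph{horosphere} $\partial O_m(p)\subset T$ is compact modulo $G_p$, and the horoballs converge to $p$ in $\overline T$ as $m\to\infty$.

\begin{lemma}\label{horo}
For each cusp $p$ we have $\sup_{g\in G}\diam gO_m(p)\to0$ as $m\to\infty$. In particular, any cocompact set misses $O_m(p)$ for large $m$. Given finitely many orbits of cusps, the corresponding closed horoballs form a locally finite family of disjoint sets when $m$ is large.
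\end{lemma}

\begin{proof}
By the convergence property there is $\eta>0$ such that each non-trivial element of $G$ moves some point of $S^2$ by at least $\eta$. Suppose that $\diam g_nO_{m_n}(p)\ge\varepsilon$ with $m_n\to\infty$. Fix a non-trivial translation $h\in G_p$. Considering $g_nhg_n^{-1}$, we find $w_n\ne p$ with $d(g_nw_n,g_nhw_n)\ge\eta$. After multiplying $g_n$ on the right by a translation in $G_p$, we may assume that the $w_n$ lie in a fixed compact set $F\subset S^2-\{p\}$.

Pass to a constant or collapsing subsequence. In the collapsing case the repelling point lies in $F\cup hF$, so it is not $p$. In both cases $\diam g_nO_{m_n}(p)\to0$, which is a contradiction. The second assertion follows because the closure of $gO_m(p)$ meets $S^2$.

For the last assertion, note that the horospheres $\partial O_1(p)$ form a locally finite family with cocompact union. For large $m$, each $O_m(q)$ misses this union. If $q\ne p$, then $O_m(q)$ is not contained in $O_1(p)$, whose closure meets $S^2$ only in $p$. So $O_m(q)$ is disjoint from $O_1(p)$, and the assertion follows.
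\end{proof}

Let $\Phi_p$ be the family of closed sets $F\subset T$ such that $F-O_m(p)$ is compact for all $m$. The closure of such a set in $\overline T$ is contained in $F\cup\{p\}$. By Lemma~\ref{horo}, the set $F\cup\{p\}$ is slight.

\begin{lemma}\label{cusps}
If $H_2(G;\Q)$ is finite-dimensional, then $G$ has finitely many orbits of cusps.
\end{lemma}

\begin{proof}
The space $T$ is a rational homology 3--sphere. The spectral sequence of the covering $T\to G\backslash T$ therefore gives a map $H_2(G;\Q)\to H_5(G\backslash T;\Q)$, which is natural for subgroups. For the translation subgroup $B\le G_p$ this map is an isomorphism, and its target is generated by the class of $B\backslash\partial O_m(p)$. So the class of $G_p\backslash\partial O_m(p)$ lies in the image of $H_2(G;\Q)$.

Take $l$ inequivalent cusps, and take $m$ large. Their horoballs project to disjoint neighbourhoods of $l$ ends of $G\backslash T$. Intersecting with proper lines joining the last end to the others shows that the first $l-1$ classes are independent. Hence $l\le\dim H_2(G;\Q)+1$.
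\end{proof}

\section{Chains and cochains}\label{chains}

Now let $G$ be finitely generated, with a word metric. Let $\Pi$ be a union of finitely many orbits of cusps, possibly empty. Choose representatives $p_i$ of these orbits, and for $p\in Gp_i$ put $G(p)=\{g: gp_i=p\}$. The \emph{coned-off graph} $\Gamma$ has vertex set $G\sqcup\Pi$. It consists of the Cayley graph together with an edge from $p$ to each element of $G(p)$.

For $r\ge1$ let $X_r$ be the following simplicial complex with the same vertices. A simplex is a subset $\sigma\subset G$ of diameter at most $r$, to which we may add one cusp $p$ provided that $\sigma$ lies in the $r$--neighbourhood of $G(p)$. Each element of $G$ lies in finitely many simplices, and hence so does each edge. Chains have rational coefficients. The \emph{size} of a chain is the number of simplices occurring in it, whatever their coefficients.

On $T$ we use rational Alexander--Spanier cochains, modulo those that are locally zero. A 0--cochain is just a function, and it is a cocycle if it is locally constant. We have $H^j_c(T)=0$ for $j<3$ and $H^3_c(T)=\Q$. The cohomology with supports in $\Phi_p$ vanishes in all degrees. Indeed, in the coordinates chosen for $p$, a cofinal part of $\Phi_p$ consists of preimages of regions above the graphs of proper positive functions. For such a set $F$ the inclusion $T-F\to T$ is a homotopy equivalence.

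Let $\Sigma\subset T$ be the image of a section of $\pi$, so that $\Sigma$ is a properly embedded copy of $\mathbb R^3$. Choose a compactly supported 3--cocycle $\theta$ taking the value 1 on $[\Sigma]$. Its translates also take the value 1.

Fix $r$. There are equivariant linear maps
\[
P\colon C_j(X_r)\to C^{3-j}(T),\qquad j=0,1,2,
\]
with $\delta P=P\partial$, $P(g)=g\theta$ for $g\in G$, and $P(p)=0$ for $p\in\Pi$. They can be chosen so that $P(\sigma)$ has compact support if $\sigma\subset G$, and has support in $\Phi_p$ if $p\in\sigma$. To construct them, treat one orbit of simplices at a time. Use the cohomology computed above to solve $\delta P(\sigma)=P(\partial\sigma)$, and average over the finite stabilizer of $\sigma$.

Fix $m$ as in the last part of Lemma~\ref{horo}, and put $O=\bigcup_{p\in\Pi}O_m(p)$. There is a cocompact set $N_0\supset\partial O$ such that all the cochains $P(\sigma)$ are supported in $N_0\cup O$.

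Let $K\subset T$ be a compact set with $N_0\subset\operatorname{int}GK$. The \emph{shadow} of a cochain $\beta$ is
\[
\sh\beta=\{g\in G: gK\cap\supp\beta\neq\emptyset\}.
\]
The next lemma converts statements about cochains back into statements about chains.

\begin{lemma}\label{back}
There are constants $r'$ and $c$, depending on the choices above, with the following property. Let $z$ be a 1--cycle of size $n$ in $\Gamma$, and suppose that
\[
P(z)=\delta\beta+\kappa_1+\dots+\kappa_k.
\]
Here $\beta$ is a 1--cochain supported in $\operatorname{int}GK\cup O$ with finite shadow, and the $\kappa_i$ are 2--cocycles with compact supports in $\operatorname{int}GK-\overline O$. Then in $X_{r'}$ we have
\[
z=\partial\alpha+y_1+\dots+y_k,
\]
where $\alpha$ has size at most $c(n+|\sh\beta|)$, and $y_i$ is a 1--cycle of size at most $c|\sh\kappa_i|$ whose vertices are elements of $G$ within distance $r'$ of $\sh\kappa_i$.
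\end{lemma}

\begin{proof}
Consider the finitely many cochains $\beta$, $\kappa_i$, $P(e)$, $P(g)$, where $e$ and $g$ run over the edges and vertices of $z$. Their shadows are finite; for an edge ending at a cusp this follows from Lemma~\ref{horo}. Each support has an open neighbourhood in $\operatorname{int}GK\cup O$ meeting the same translates of $K$. For $\kappa_i$ we take this neighbourhood to be relatively compact and disjoint from $\overline O$.

Choose representatives for the cochains. Triangulate $\Sigma$ so finely that the identities between them hold on all simplices, and that each vanishes on the simplices not contained in its neighbourhood. We also require that a simplex meets at most one horoball, and that a simplex meeting $gK$ lies in $gK'$, where $K'$ is a fixed compact neighbourhood of $K$.

For a vertex $t\in GK\cup O$ put $\nu(t)=p$ if $t\in O_m(p)$. Otherwise choose $\nu(t)\in G$ with $t\in\nu(t)K$. Horospheres are compact modulo their stabilizers, so $\nu$ sends the relevant simplices to simplices of $X_{r'}$, for a uniform $r'$. It collapses those contained in a horoball. For each of our cochains $\gamma$ put
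\[
D\gamma=\pm\nu_*([\Sigma]\cap\gamma),
\]
with the usual signs making cap product a chain map. This is a finite chain. For $\gamma$ of degree 1 or 2, the elements of $G$ occurring in it lie at bounded distance from $\sh\gamma$, and its size is at most a constant times $|\sh\gamma|$. The chains $y_i=D\kappa_i$ are cycles of the required kind, and
\[
DP(z)=\partial D\beta+\textstyle\sum y_i .
\]

It remains to compare $z$ with $DP(z)$. Put $\rho(g)=DP(g)$, $\rho(e)=DP(e)$ and $\rho(p)=p$. Each $\rho(g)$ has augmentation 1, and we claim that $\partial\rho(e)=\rho(\partial e)$. This is clear if $e$ is an edge of the Cayley graph. If $e$ ends at $p$, the locally finite chain $[\Sigma]\cap P(e)$ is the sum of a finite chain and a chain in $O_m(p)$. The formula therefore holds up to a multiple of $p$, and augmentations show that the multiple is zero.

By equivariance of $P$, the chains $\rho(g)$ and $\rho(e)$ lie uniformly near $g$ and $e$ respectively. Here a cusp $q$ counts as near a group element when $G(q)$ is near it. Enlarge $r'$. Coning from $g$ gives a 1--chain $h(g)$ of bounded size with boundary $\rho(g)-g$. Put $h(p)=0$. Coning from an endpoint of $e$ in $G$ then fills the cycle $\rho(e)-e-h(\partial e)$ with a chain of bounded size. Summing over the edges of $z$ shows that $DP(z)-z$ bounds a chain of size at most a constant times $n$.
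\end{proof}

We shall need to cut cochains off outside a neighbourhood of $N_0\cup O$. Choose a cocompact neighbourhood $N_1$ of $N_0$, put $M=N_1\cup O$, and let $\chi$ be the characteristic function of $M$. The frontier $\partial M$ is cocompact and misses $N_0\cup O$. Cover it by finitely many orbits of connected, relatively compact open sets whose closures miss $N_0\cup O$. We call these sets \emph{patches}, and their union $C$ the \emph{collar}.

The components $C_\omega$ of $C$ fall into finitely many orbits. The stabilizer $G_\omega$ of $C_\omega$ acts properly and cocompactly on the intersection graph of the patches in $C_\omega$. This graph is connected and locally finite, so $G_\omega$ is finitely generated and quasi-isometric to it.

If $b$ is a 1--cochain with $\delta b=P(z)$, then $\chi=1$ near the support of $\delta b$. Therefore
\begin{equation}\label{cut}
P(z)=\delta(\chi\cup b)-\delta\chi\cup b .
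\end{equation}
The last term is a cocycle supported in $\partial M$.

\section{Hyperbolicity}

In this section $G$ is of type $FP_2$ over $\Q$. Then $H_2(G;\Q)$ is finite-dimensional, so by Lemma~\ref{cusps} we may take $\Pi$ to be the set of all cusps. Cusp stabilizers are finitely generated. We can therefore choose $r$ so that every 1--cycle in $\Gamma$ bounds in $X_r$. Construct $P$, $M$ and $C$ as in Section~\ref{chains}, and choose $K$ with $N_1\cup\overline C\subset\operatorname{int}GK$.

Associate to a vertex $g$ of $\Gamma$ the point $gt_0\in\overline T$, and to a cusp the cusp itself. For an edge $e$, let $A_e$ be the union of $\supp P(e)$ and the points associated to the ends of $e$. These sets are slight and fall into finitely many orbits. For a circuit $z$ put $A(z)=\bigcup_{e\in z}A_e$, and define
\[
\cH_\varepsilon(z)=\{g\in G:\diam g^{-1}A(z)\ge\varepsilon\}.
\]
This is the set of points of view from which $z$ looks large.

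\begin{lemma}\label{hull}
For fixed $\varepsilon>0$, we have $|\cH_\varepsilon(z)|=o(n^2)$, uniformly over circuits $z$ of length $n$.
\end{lemma}

\begin{proof}
Fix an integer $k\ge1$ and put $\eta=\varepsilon/15k$. Since the $A_e$ are slight, at most $c_kn$ elements $g$ have $\diam g^{-1}A_e\ge\eta$ for some edge $e$ of $z$. Here $c_k$ does not depend on $z$.

Let $g$ be any other element of $\cH_\varepsilon(z)$. Let $a_0,\dots,a_{n-1}$ be the points associated to the successive vertices of $z$. The numbers $d(g^{-1}a_0,g^{-1}a_i)$ start at zero, change by less than $\eta$ at each step, and reach at least $\varepsilon/2-\eta\ge\varepsilon/3$. So each of the intervals $[\varepsilon/15,2\varepsilon/15]$ and $[3\varepsilon/15,4\varepsilon/15]$ contains at least $k$ of them. There are thus at least $k^2$ pairs $(i,j)$ for which $g^{-1}a_0$, $g^{-1}a_i$, $g^{-1}a_j$ are pairwise at least $\varepsilon/15$ apart.

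By \eqref{three}, a given pair arises from at most $c(\varepsilon/15)$ elements $g$. Hence
\[
|\cH_\varepsilon(z)|\le c_kn+c(\varepsilon/15)\,n^2/k^2 .
\]
Since $k$ is arbitrary, the lemma follows.
\end{proof}

\begin{proposition}\label{area}
There are an integer $s$ and a non-decreasing function $a(n)=o(n^2)$ such that every circuit of length $n$ in $\Gamma$ bounds a chain of size at most $a(n)$ in $X_s$.
\end{proposition}

\begin{proof}
Let $U$ be a relatively compact open neighbourhood of $K$. Call a half-space \emph{small} if it misses $\overline U$. Only finitely many $\gamma\in G$ satisfy $\gamma U\cap U\ne\emptyset$. So there is $\varepsilon'>0$ with the following property: if $V,V'$ are half-spaces of diameter less than $\varepsilon'$, and if $\gamma U\cap U$ and $V\cap\gamma V'$ are non-empty, then $V\cup\gamma V'$ lies in a small half-space.

A translate of a set $A_e$ can have very small diameter only if it is close to $S^2$. We can therefore choose $\varepsilon>0$ so that any set of diameter less than $\varepsilon$ containing such a translate lies in a half-space of diameter less than $\varepsilon'$. All these choices are independent of the circuit.

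Let $z$ be a circuit of length $n$. Write $A=A(z)$ and $\cH=\cH_\varepsilon(z)$. Choose a 2--chain $\alpha_0$ in $X_r$ with boundary $z$, and put $b_0=P(\alpha_0)$. Then $\delta b_0=P(z)$ is supported in $A$, and $b_0$ vanishes on the collar. The support of $b_0$ is slight, and it accumulates at only finitely many points of $S^2$. We have no control over the size of $\alpha_0$.

\medskip\noindent\textbf{Step 1.}\quad We show that $b_0$ has a primitive away from $\cH$.

Suppose that $V$ is a small half-space and that $A\subset gV$. Then $b_0$ is a cocycle on $g(T-V)$. This set is connected and has no first rational cohomology, so $b_0$ is there the coboundary of a function. The function is constant near each point of the open disc $g(S^2-V)$, apart from the finitely many accumulation points of $\supp b_0$. A disc minus a finite set is connected, so the constant is the same at all these points. Normalize it to be zero. The resulting primitive is unique, and it restricts to the corresponding primitive when $V$ is enlarged.

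For each $g\notin\cH$ choose a half-space $V_g\supset g^{-1}A$ of diameter less than $\varepsilon'$. Let $f_g$ be the normalized primitive on $g(T-V_g)$, a set that contains $gU$. Suppose that $g,h\notin\cH$ and that $gU$ meets $hU$. Both $gV_g$ and $hV_h$ contain $A$, so their union lies in $gV$ for some small half-space $V$. Hence $f_g=f_h$ on $g(T-V)$, which contains $gU$.

The functions $f_g$ thus fit together to give a function $f$ with $\delta f=b_0$ on the open set
\[
W=\bigcup_{g\notin\cH}gU .
\]
Extend $f$ by zero outside $W$.

The set $A\cup\supp b_0$ is slight. So for all but finitely many $g$ it lies in $gV$ for a half-space $V$ of diameter less than $\varepsilon'$, and $V\cup V_g$ lies in a small half-space. For these $g$ the function $f$ vanishes on $gU$. Therefore $f$ has compact support.

\medskip\noindent\textbf{Step 2.}\quad We cut off at the collar.

Put $b=b_0-\delta f$. Then $\delta b=P(z)$, and $b$ vanishes on $W$, so that $\sh b\subset\cH$. On the collar we have $b=-\delta f$. Let $\beta_\omega$ be the part of $\delta\chi\cup f$ supported in $C_\omega$, and put $\kappa_\omega=-\delta\beta_\omega$. These cochains have compact support, and only finitely many are non-zero. Since $\delta(\delta\chi\cup f)=-\delta\chi\cup\delta f=\delta\chi\cup b$, equation \eqref{cut} becomes
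\begin{equation}\label{sum}
P(z)=\delta(\chi\cup b)+\sum_\omega\kappa_\omega .
\end{equation}

Call a patch \emph{bad} if it meets $gU$ for some $g\in\cH$. Let $n_\omega$ be the number of bad patches in $C_\omega$. In what follows $c$ denotes various constants independent of $z$. We have $\sum n_\omega\le c|\cH|$. A patch that is not bad lies in $W$, and on it $\delta f=b_0=0$, so $f$ is constant there. It follows that $\kappa_\omega$ is supported in the bad patches, and that $|\sh\kappa_\omega|\le cn_\omega$.

Suppose that $G_\omega$ is not amenable. Consider the patches of $C_\omega$ that are not bad and on which $f\neq0$. They form a finite set of vertices of the intersection graph, and every vertex adjacent to this set but outside it is bad. By non-amenability the set has at most $cn_\omega$ elements. Hence $|\sh\beta_\omega|\le cn_\omega$.

Let $\beta$ be $\chi\cup b$ minus the sum of the $\beta_\omega$ for which $G_\omega$ is not amenable. Then $|\sh\beta|\le c|\cH|$, and \eqref{sum} expresses $P(z)$ as $\delta\beta$ plus the sum of the remaining $\kappa_\omega$. Lemma~\ref{back} gives
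\[
z=\partial\alpha+\sum_{G_\omega\text{ amenable}}y_\omega .
\]
Here $\alpha$ has size at most $c(n+|\cH|)$. The cycle $y_\omega$ has size at most $cn_\omega$, and lies within uniformly bounded distance of a $G_\omega$--orbit in $G$.

\medskip\noindent\textbf{Step 3.}\quad We fill the cycles $y_\omega$.

If $G_\omega$ has finite index in the stabilizer of a cusp $p$, then $y_\omega$ lies at bounded distance from $G(p)$. We fill it by coning from $p$.

Otherwise $G_\omega$ is finite or virtually cyclic. Then $y_\omega$ lies at bounded distance from a vertex, or from a periodic line embedded in some $X_s$. Project $y_\omega$ to this vertex or line. The projection is a 1--cycle in a tree, and so is zero. It is homologous to $y_\omega$ by a chain with boundedly many triangles for each edge of $y_\omega$.

In both cases $y_\omega$ bounds a chain of size at most $cn_\omega$ in $X_s$. The constants $c$ and $s$ are uniform, because there are finitely many orbits of components $C_\omega$. Altogether $z$ bounds a chain of size at most $c(n+|\cH|)$. Lemma~\ref{hull} completes the proof.
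\end{proof}

\begin{theorem}\label{hyp}
Let $G$ be a convergence group on $S^2$ that is finitely presented, or more generally of type $FP_2$ over $\Q$. Then $G$ has finitely many conjugacy classes of maximal virtually $\Z^2$ subgroups, and is hyperbolic relative to them. In particular $G$ is finitely presented, and it is hyperbolic if it contains no $\Z^2$.
\end{theorem}

\begin{proof}
The group $G$ acts on $\Gamma$ with finite edge stabilizers and finitely many orbits of edges. The infinite vertex stabilizers are the cusp stabilizers. By \cite{Bo2} it suffices to show that $\Gamma$ is hyperbolic and \emph{fine}, the latter meaning that each edge lies in finitely many circuits of each length.

Let $z$ be a circuit of length $n$ through an edge $e$, and let $\alpha$ be a filling given by Proposition~\ref{area}. Retain only those triangles of $\alpha$ that are joined to $e$ by a sequence of triangles of $\alpha$ meeting along edges. The boundary of the resulting chain is a cycle supported in $z$ and containing $e$, so it equals $z$. Each edge of $X_s$ lies in finitely many triangles, so there are finitely many possibilities for $z$. Thus $\Gamma$ is fine.

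For hyperbolicity we use a criterion of Bonk \cite{Bon}. A \emph{$t$--detour} is a path that avoids the $t$--ball about some point $v$ of a geodesic joining its endpoints. If the least length of a $t$--detour grows faster than linearly in $t$, then the space is hyperbolic. We may take $v$ to be a vertex and $t$ to be an integer.

From a $t$--detour of length $l$ we extract a circuit $z$ of length at most $2l$. It consists of a geodesic $\sigma$ through $v$ and a path staying at distance at least $t$ from $v$. Let $\alpha$ be a filling of $z$ of size at most $a(2l)$. Let $L$ bound the diameter in $\Gamma$ of the simplices of $X_s$.

For $0<j<t$, let $\alpha_j$ and $\sigma_j$ be the parts of $\alpha$ and $\sigma$ whose vertices are all within distance $j$ of $v$. Consider the chain
\[
\partial\alpha_j-\sigma_j=(z-\sigma_j)-\partial(\alpha-\alpha_j).
\]
Each of its edges belongs to a triangle of $\alpha$ with one vertex within distance $j$ of $v$ and another further away. Its boundary is the difference of the endpoints of $\sigma_j$, which are $2j$ apart. So it has at least $2j/L$ edges, and there are at least $2j/3L$ such triangles. A triangle is counted for at most $L$ values of $j$. Summing over $j$ gives
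\[
a(2l)\ge t(t-1)/3L^2 .
\]
Since $a(n)=o(n^2)$, it follows that $l/t\to\infty$ as $t\to\infty$.
\end{proof}

\section{Kleinian groups}

For a set $\Omega$, write $\Delta(\Omega)$ for the kernel of the augmentation $\Z\Omega\to\Z$. We use the following results.

\begin{itemize}
\item[(A)] A hyperbolic group with boundary $S^2$ acts properly and cocompactly on $\HH$ with finite kernel \cite{O}. By \cite{GMS} it follows that a torsion-free group which is hyperbolic relative to free abelian subgroups, with Bowditch boundary $S^2$, is a lattice in $\operatorname{Isom}\HH$.

\item[(B)] A torsion-free group that is hyperbolic relative to a finite family of $\Z^2$ subgroups has a finite classifying space \cite{Da1}. If it forms a $PD_3$ pair with this family, or is a $PD_3$ group when the family is empty, then its boundary is $S^2$ \cite{BM,MW,TW}.

\item[(C)] Let $H$ be a 2--dimensional duality group whose dualizing module is $\Delta(\Omega)$ for an $H$--set $\Omega$. Then $\Omega$ has finitely many orbits, and $H$ forms an orientable $PD_3$ pair with their stabilizers. These stabilizers are closed orientable surface groups. Amalgamating two orientable $PD_3$ pairs along a boundary subgroup gives an orientable $PD_3$ pair or group \cite{BE,DD}.

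\item[(D)] Suppose that $J$ is hyperbolic relative to a subgroup $F$, and that $F$ embeds in a finitely generated group $H$. Then $H*_FJ$ is hyperbolic relative to $H$ \cite{Da2}. A peripheral subgroup that is itself relatively hyperbolic may be replaced by its own peripheral subgroups \cite{DS}.
\end{itemize}

\begin{proposition}\label{one}
Let $G$ be a torsion-free convergence group on $S^2$, and let $H$ be a finitely presented one-ended subgroup. Then $H$ is isomorphic to a Kleinian group. If $H$ has infinite index in $G$, this Kleinian group can be chosen to have non-empty ordinary set.
\end{proposition}

\begin{proof}
The conclusion is clear if $H$ is $\Z^2$ or the fundamental group of a closed hyperbolic surface. So assume that no closed surface subgroup has finite index in $H$.

By Theorem~\ref{hyp}, $H$ is hyperbolic relative to its cusp stabilizers $H_p$, which are isomorphic to $\Z^2$. By (B) it has a finite classifying space. Let $n\ge2$ be its cohomological dimension, and put $D=H^n(H;\Z H)$ and $Y=H\backslash T$.

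For any $H$--module $V$, the spectral sequence of the covering $T\to Y$ has the term $H_n(H;H_3(T;V))=H_n(H;V)$ in its top corner. Combining this with Poincar\'e duality in $Y$ gives natural isomorphisms
\begin{equation}\label{dual}
\Hom_H(D,V)\cong H_n(H;V)\cong H_{n+3}(Y;V)\cong H^{3-n}_c(Y;V).
\end{equation}
Since $D\ne0$, we have $n\le3$, and $n=3$ only if $Y$ is compact. If $Y$ is compact, then $H$ has finite index in $G$ and is hyperbolic with boundary $S^2$ by \cite{Bo1}. In that case (A) applies. Assume from now on that $Y$ is not compact, so that $n=2$.

\medskip\noindent\textbf{Step 1.}\quad We show that $H$ carries a $PD_3$ pair.

As $H$ has one end, $H^1(H;RH)=0$ for $R=\Z$ and for $R=\Z/q$, $q$ prime. Hence $D$ is torsion-free, and $H$ is a duality group.

Let $N$ run over the $H$--cocompact subsets of $T$, and let $\Omega_N$ be the set of components of $T-N$. Apply \eqref{dual} to $V=\Hom_\Z(\Z H,A)$, where $A$ is a torsion-free abelian group. Since $H^1(T;A)=0$, we obtain
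\[
\Hom_\Z(D,A)\cong\varinjlim H^1(T,T-N;A)\cong\varinjlim\Hom_\Z(\Delta(\Omega_N),A),
\]
naturally in $A$ and equivariantly. By Yoneda's lemma this isomorphism is induced by compatible $H$--maps $u_N\colon D\to\Delta(\Omega_N)$. Taking $A=D$ shows that $u_N$ has a left inverse for large $N$. Taking $A=\Delta(\Omega_N)$ then shows that, for all sufficiently large $N'$, the image of $u_N$ is the image of $\Delta(\Omega_{N'})$.

We use the horoballs defined for $G$. Choose $m$ so that $O_m(p)$ misses $Gt_0$ for every cusp $p$ of $H$. Fix a large $N$ containing the corresponding horospheres, and then fix a large $N'$. Let $\Omega$ be the image of $\Omega_{N'}$ in $\Omega_N$. Then $D\cong\Delta(\Omega)$. By (C), $H$ forms an orientable $PD_3$ pair with the stabilizers of $\Omega$.

\medskip\noindent\textbf{Step 2.}\quad We identify the boundary tori with the cusps.

Let $p$ be a cusp of $H$. A sufficiently deep horoball at $p$ is connected and misses $N'$. It therefore determines a point $\omega_p\in\Omega$ fixed by $H_p$. This component of $T-N$ is contained in $O_m(p)$. Its stabilizer is a surface group containing the maximal abelian subgroup $H_p$, and so equals $H_p$.

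A subgroup $B\cong\Z^2$ of $H$ fixes at most one point of $\Omega$. To see this, take the homology sequence of the pair with coefficients $V=\Z[H/B]$. By duality and Shapiro's lemma it contains an exact sequence
\[
V^H\longrightarrow H_2(B;\Z\Omega)\longrightarrow H_2(B;\Z)=\Z .
\]
Two fixed points would give a summand $\Z^2$ of the middle term. Then $V^H\ne0$, so $B$ would have finite index in $H$, contrary to our assumption. It follows that the points of $\Omega$ with abelian stabilizer are exactly the $\omega_p$.

Suppose that every point of $\Omega$ is of this form. Then $T-N'$ is covered by the horoballs $O_m(p)$, so $Gt_0\subset N'$ and $H$ has finite index in $G$. By (B) and (A), $H$ is a lattice in $\operatorname{Isom}\HH$. It preserves orientation because the pair is orientable.

\medskip\noindent\textbf{Step 3.}\quad We close up the remaining boundary.

We may now assume that the pair has boundary subgroups $F_1,\dots,F_k$ of genus at least two, with $k\ge1$. For each $i$ choose a compact orientable hyperbolic 3--manifold with connected totally geodesic boundary of that genus \cite{PZ}. Let $J_i$ be its fundamental group. The boundary subgroup is malnormal and quasiconvex, so $J_i$ is hyperbolic relative to it \cite{Bo2}.

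Form $\widehat H$ by amalgamating each $J_i$ with $H$ along $F_i$. By (D), the torsion-free group $\widehat H$ is hyperbolic relative to $H$, and hence relative to the groups $H_p$. By (C) and Step 2, it forms an orientable $PD_3$ pair with these same groups. So (B) and (A) show that $\widehat H$ is a lattice in $PSL_2(\mathbb C)$.

The subgroup $H$ is peripheral in $\widehat H$, and therefore undistorted. It is thus geometrically finite \cite{Hr}. It has infinite index in $\widehat H$, so it has infinite covolume, and its ordinary set is non-empty.
\end{proof}

\begin{theorem}\label{klein}
Every torsion-free finitely presented convergence group on $S^2$ is isomorphic to a Kleinian group.
\end{theorem}

\begin{proof}
By the theorems of Grushko and Stallings, the group is a free product of finitely many infinite cyclic and one-ended groups. The factors are retracts, so they are finitely presented. If there is just one factor, it is cyclic or Proposition~\ref{one} applies. Otherwise every factor has infinite index, and so is isomorphic to a Kleinian group with non-empty ordinary set. Klein's combination theorem then shows that suitable conjugates of these groups generate a Kleinian group isomorphic to their free product.
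\end{proof}

Without (A), the argument shows that each one-ended factor is a surface group, or embeds in a torsion-free relatively hyperbolic group with abelian peripheral subgroups and boundary $S^2$. Thus Cannon's conjecture is the only input from \cite{O} that is needed.

\section{Finitely generated groups}

We now ask when finite generation implies finite presentation. Consider the following condition on the Cayley graph of a finitely generated group.
\begin{itemize}
\item[$(*)$] There is $r$ such that every finitely supported rational 1--cochain vanishing on the loops of length at most $r$ vanishes on all loops.
\end{itemize}
A finitely presented group clearly satisfies $(*)$. So does a finitely generated group $G$ for which $\Q G$ embeds in a division ring. Indeed, with $d$ generators the finitely supported cochains form the module $(\Q G)^d$. Vanishing on all translates of a given loop is a single linear equation over $\Q G$. Over the division ring, finitely many of these equations imply all the others.

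\begin{theorem}\label{core}
A finitely generated convergence group $G$ on $S^2$ that satisfies $(*)$ is finitely presented.
\end{theorem}

\begin{proof}
Use the constructions of Section~\ref{chains} with $\Pi=\emptyset$ and with $r$ given by $(*)$. Let $\mathcal F$ be the $\Q G$--module of functions on the collar that are constant on all but finitely many patches. Let $\mathcal F_0$ be the submodule spanned by the locally constant functions and the functions supported in finitely many patches.

Modulo $\mathcal F_0$, a member of $\mathcal F$ is the same thing as a function with finite coboundary on the intersection graph of the patches, taken modulo finitely supported and locally constant functions. So $\mathcal F/\mathcal F_0$ is a finite sum of modules induced from the $H^1(G_\omega;\Q G_\omega)$.

Each $G_\omega$ is a finitely generated convergence group on $S^2$, and so is accessible by \cite[Corollary 3.6]{Du}. Take a splitting over finite groups whose vertex groups have at most one end. The Mayer--Vietoris sequence shows that $H^1(G_\omega;\Q G_\omega)$ is a quotient of the permutation module on the oriented edges of the Bass--Serre tree. Hence $\mathcal F/\mathcal F_0$ is finitely generated.

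For $\varphi\in\mathcal F$, the cocycle $\kappa(\varphi)=\delta\chi\cup\delta\varphi$ has compact support. It is therefore the coboundary of a compactly supported cochain, since $H^2_c(T)=0$. For $\varphi\in\mathcal F_0$ this cochain can be supported in $\partial M$. Choose such cochains also for finitely many generators of $\mathcal F/\mathcal F_0$. By equivariance, there is then a single cocompact set $N_2\supset M$ such that every $\kappa(\varphi)$ is the coboundary of a cochain with compact support in $N_2$.

Let $z$ be a 1--cycle in the Cayley graph, and choose a compactly supported $b$ with $\delta b=P(z)$. Then $b$ is a cocycle on the collar, and we claim that it is a coboundary there.

Let $\gamma$ be a loop in $C$. Since $H_1(T;\Q)=0$, we have $\gamma=\partial\sigma$ for a rational 2--chain $\sigma$ in $T$, which we subdivide finely. The function $e\mapsto\langle P(e),\sigma\rangle$ is a finitely supported 1--cochain on $X_r$. Its value on the boundary of a triangle $\tau$ is
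\[
\langle\delta P(\tau),\sigma\rangle=\langle P(\tau),\gamma\rangle=0,
\]
because $P(\tau)$ is supported in $N_0$. By $(*)$ it vanishes on $z$. Thus $\langle b,\gamma\rangle=\langle P(z),\sigma\rangle=0$, which proves the claim.

Write $b=\delta\varphi$ on $C$. Then $\varphi\in\mathcal F$, and \eqref{cut} gives $P(z)=\delta(\chi\cup b)-\kappa(\varphi)$. So $P(z)$ is the coboundary of a cochain with compact support in $N_2$. Apply Lemma~\ref{back} with $N_2\subset\operatorname{int}GK$. It shows that $z$ bounds in $X_{r'}$, where $r'$ does not depend on $z$. Hence $G$ is of type $FP_2$ over $\Q$, and it is finitely presented by Theorem~\ref{hyp}.
\end{proof}

\begin{corollary}\label{final}
For a finitely generated convergence group $G$ on $S^2$ the following are equivalent.
\begin{itemize}
\item[\rm(i)] A subgroup of finite index is isomorphic to a Kleinian group.
\item[\rm(ii)] $G$ is finitely presented and virtually torsion-free.
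\item[\rm(iii)] For some subgroup $G_0$ of finite index, $\Q G_0$ embeds in a division ring.
\end{itemize}
If $\Q G$ itself embeds in a division ring, then $G$ is isomorphic to a Kleinian group.
\end{corollary}

\begin{proof}
If $\Q G_0$ embeds in a division ring, then $G_0$ is torsion-free and satisfies $(*)$. It is finitely presented by Theorem~\ref{core}, and is isomorphic to a Kleinian group by Theorem~\ref{klein}. This proves the last assertion, and shows that (iii) implies (ii). Theorem~\ref{klein} shows that (ii) implies (i).

Finally, a finitely generated linear group in characteristic zero embeds in some $GL_n(\Z_p)$, and the rational group ring of a deep congruence subgroup embeds in a division ring \cite{FL}. So (i) implies (iii).
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BM} M Bestvina, G Mess, \emph{The boundary of negatively curved groups}, J. Amer. Math. Soc. 4 (1991) 469--481

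\bibitem{BE} R Bieri, B Eckmann, \emph{Relative homology and Poincar\'e duality for group pairs}, J. Pure Appl. Algebra 13 (1978) 277--319

\bibitem{Bon} M Bonk, \emph{Quasi-geodesic segments and Gromov hyperbolic spaces}, Geom. Dedicata 62 (1996) 281--298

\bibitem{Bo1} B\,H Bowditch, \emph{A topological characterisation of hyperbolic groups}, J. Amer. Math. Soc. 11 (1998) 643--667

\bibitem{Bo2} B\,H Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. 22 (2012) 1250016

\bibitem{CJ} A Casson, D Jungreis, \emph{Convergence groups and Seifert fibered 3--manifolds}, Invent. Math. 118 (1994) 441--456

\bibitem{Da1} F Dahmani, \emph{Classifying spaces and boundaries for relatively hyperbolic groups}, Proc. London Math. Soc. 86 (2003) 666--684

\bibitem{Da2} F Dahmani, \emph{Combination of convergence groups}, Geom. Topol. 7 (2003) 933--963

\bibitem{DD} W Dicks, M\,J Dunwoody, \emph{Groups acting on graphs}, Cambridge University Press (1989)

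\bibitem{DS} C Dru\c tu, M Sapir, \emph{Tree-graded spaces and asymptotic cones of groups}, Topology 44 (2005) 959--1058

\bibitem{Du} M\,J Dunwoody, \emph{Folding sequences}, Geom. Topol. Monogr. 1 (1998) 139--158

\bibitem{FL} D\,R Farkas, P\,A Linnell, \emph{Congruence subgroups and the Atiyah conjecture}, Contemp. Math. 420 (2006) 89--102

\bibitem{Ga} D Gabai, \emph{Convergence groups are Fuchsian groups}, Ann. of Math. 136 (1992) 447--510

\bibitem{GM} F\,W Gehring, G\,J Martin, \emph{Discrete quasiconformal groups I}, Proc. London Math. Soc. 55 (1987) 331--358

\bibitem{GMS} D Groves, J\,F Manning, A Sisto, \emph{Boundaries of Dehn fillings}, Geom. Topol. 23 (2019) 2929--3002

\bibitem{Hr} G\,C Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. 10 (2010) 1807--1856

\bibitem{HW} G\,C Hruska, G\,S Walsh, \emph{Planar boundaries and parabolic subgroups}, Math. Res. Lett. 30 (2023)

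\bibitem{JL} A Jaikin-Zapirain, M Linton, \emph{On the coherence of one-relator groups and their group algebras}, Ann. of Math. 201 (2025)

\bibitem{KK1} M Kapovich, B Kleiner, \emph{Hyperbolic groups with low-dimensional boundary}, Ann. Sci. \'Ecole Norm. Sup. 33 (2000) 647--669

\bibitem{KK2} M Kapovich, B Kleiner, \emph{Coarse Alexander duality and duality groups}, J. Differential Geom. 69 (2005) 279--352

\bibitem{KiK} D Kielak, P Kropholler, \emph{Isoperimetric inequalities for Poincar\'e duality groups}, Proc. Amer. Math. Soc. 149 (2021) 4685--4698

\bibitem{Li} P\,A Linnell, \emph{Division rings and group von Neumann algebras}, Forum Math. 5 (1993) 561--576

\bibitem{MW} J\,F Manning, O\,H Wang, \emph{Cohomology and the Bowditch boundary}, Michigan Math. J. 69 (2020) 633--669

\bibitem{MS} G\,J Martin, R\,K Skora, \emph{Group actions on the 2--sphere}, Amer. J. Math. 111 (1989) 387--402

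\bibitem{MP} E Mart\'inez-Pedroza, \emph{A note on fine graphs and homological isoperimetric inequalities}, Canad. Math. Bull. 59 (2016) 170--181

\bibitem{O} OpenAI, \emph{A modulus proof of Cannon's conjecture}, preprint (September 2026), \texttt{github.com/openai/math}

\bibitem{PZ} L Paoluzzi, B Zimmermann, \emph{On a class of hyperbolic 3--manifolds and groups with one defining relation}, Geom. Dedicata 60 (1996) 113--123

\bibitem{Sc} G\,P Scott, \emph{Finitely generated 3--manifold groups are finitely presented}, J. London Math. Soc. 6 (1973) 437--440

\bibitem{Su} B Sun, \emph{A dynamical characterization of acylindrically hyperbolic groups}, Algebr. Geom. Topol. 19 (2019) 1711--1745

\bibitem{TW} B Tshishiku, G Walsh, \emph{On groups with $S^2$ Bowditch boundary}, Groups Geom. Dyn. 14 (2020) 791--811

\bibitem{Tu} P Tukia, \emph{Convergence groups and Gromov's metric hyperbolic spaces}, New Zealand J. Math. 23 (1994) 157--187

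\bibitem{Ya} A Yaman, \emph{A topological characterisation of relatively hyperbolic groups}, J. Reine Angew. Math. 566 (2004) 41--89

\end{thebibliography}
\end{document}
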